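# The K-theory ring of every compact connected Lie group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hodgkin's theorem says that the K-theory of a simply connected compact Lie group is an exterior algebra. We remove the hypothesis on the fundamental group. For every compact connected Lie group, the K-theory ring is the homology of an explicit differential Clifford algebra. This ring can differ from the Tor ring in Hodgkin's spectral sequence. As an application, we determine the twisted K-groups of all compact simple Lie groups of rank at least two, for all twists in $H^3$.

## 1. Results

K-theory is complex and $\mathbb Z/2$-graded. Let $\tilde G$ be a compact simply connected Lie group with fundamental representations $V_1,\dots,V_n$. Hodgkin's theorem [Ho1], reproved by Baraglia and Hekmati [BH], states that $K^*(\tilde G)$ is an exterior algebra on $n$ odd generators. By [Ho1] these can be taken to be the classes $\beta_i$ of the maps $\tilde G\to U(V_i)$. We use this theorem as an input.

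### Previous results

The best general results I know for other fundamental groups are the following.

* Hodgkin's theorem extends to groups with torsion-free $\pi_1$ [Ho1].
* Held and Suter [HS] and Hodgkin [Ho2] determined the ring $K^*(G)$ when $\pi_1G$ has prime order. Petrie [Pe] treated $PU(p^r)$ less explicitly. See the introduction of [Mi2].
* For $G=\tilde G/\pi$ there is Hodgkin's spectral sequence $\operatorname{Tor}^{R(\tilde G)}(\mathbb Z,R(\pi))\Rightarrow K^*(G)$ [Ho2]. Collapse theorems for such spectral sequences [Sn, Mi1] give only an associated graded ring.

For simple $\tilde G$ and a nonzero twist $h\in H^3(\tilde G;\mathbb Z)=\mathbb Z$, the twisted K-homology is $\Lambda[n-1\text{ odd generators}]\otimes\mathbb Z/c(h)$ for an integer $c(h)$. This is due to Douglas [Do], following Hopkins and Braun [Br]. For example, $c(h)=|h|/\gcd(h,\operatorname{lcm}(1,\dots,N-1))$ for $SU(N)$.

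For non-simply connected groups there are partial results on twisted K-theory, mainly in ranks one and two [BS, MR, Ro]. Gaberdiel and Gannon [GG] computed D-brane charge groups for quotients of $SU(N)$ and asked for a K-theoretic confirmation.

### The ring

A compact connected Lie group is homeomorphic to the product of its commutator subgroup and a torus. The torus contributes an exterior tensor factor to K-theory. So it suffices to treat $G=\tilde G/\pi$, where $\pi$ is an **arbitrary** central subgroup.

Let $\Gamma$ be the character group of $\pi$. Flat line bundles make $K^*(G)$ an algebra over the $\lambda$-ring $\mathbb Z[\Gamma]=R(\pi)$. Let $d_i=\dim V_i$, and let $\chi_i\in\Gamma$ be the character by which $\pi$ acts on $V_i$. Put
$$x_i=\chi_i-1,\qquad \eta_i=\binom{d_i}{2}x_i,\qquad J=(d_1x_1,\dots,d_nx_n),\qquad \bar R=\mathbb Z[\Gamma]/J .$$
Let $C$ be the Clifford algebra over $\mathbb Z[\Gamma]$ on odd generators $e_1,\dots,e_n$, with the $\mathbb Z[\Gamma]$-linear odd derivation $\partial$, defined by
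$$e_i^2=\lambda^2(\eta_i),\qquad e_ie_j+e_je_i=\eta_i\eta_j\quad(i\ne j),\qquad \partial e_i=d_ix_i. \tag{1.1}$$
Explicitly, $\lambda^2(kx_i)=\binom k2x_i^2-kx_i$. As a complex, $C$ is the Koszul complex computing $\operatorname{Tor}^{R(\tilde G)}(\mathbb Z,R(\pi))$, but its product is deformed.

**Theorem A.** *Let $G=\tilde G/\pi$ be any compact connected semisimple Lie group, of rank $n$.*

1. *There is an isomorphism of $\mathbb Z/2$-graded $\mathbb Z[\Gamma]$-algebras $K^*(G)\cong H(C,\partial)$.*
2. *Let $g_{p,a}$ be the index in $\Gamma$ of the subgroup generated by the $\chi_i$ with $v_p(d_i)\le a$. Then $\bar R\cong\mathbb Z\oplus S$, where*
$$S=\bigoplus_p\bigoplus_{a\ge1}(\mathbb Z/p^a)^{\,g_{p,a-1}-g_{p,a}}.$$
*If $n\ge2$, then $K^0(G)\cong K^1(G)\cong\mathbb Z^{2^{n-1}}\oplus S^{2^{n-2}}$.*
3. *The deformation is necessary: for $G=SO(3)^3$, the ring $K^*(G)$ is not isomorphic to $\operatorname{Tor}^{R(\tilde G)}(\mathbb Z,R(\pi))$.*

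For $\pi=1$ the right-hand sides in (1.1) vanish, and part 1 is Hodgkin's theorem.

### Twisted K-theory

Let $G$ have simple Lie algebra. The *level* of $\tau\in H^3(G;\mathbb Z)$ is its pullback to $H^3(\tilde G;\mathbb Z)=\mathbb Z$. A twist $\tau$ is *primitive* if its pullback under multiplication is $\tau\times1+1\times\tau$.

**Theorem B.** *Let $G$ be compact, connected and simple, of rank $n\geq2$. Let $\tau\in H^3(G;\mathbb Z)$ have level $h\neq0$, and put $c=c(h)$. Then*
$$K^0(G,\tau)\cong K^1(G,\tau)\cong M^{2^{n-2}},\qquad M=\bar R/c\bar R,$$
*with the following two exceptions to the formula for $M$.*

* *If $G=PSO(4k)$ and $\tau$ is not primitive, then $M=\mathbb Z/c$.*
* *Let $G=PU(N)$ with $N$ a power of $2$. If $4\mid c$, then $M=\bar R/\frac c2\bar R$. If $c\equiv2\pmod 4$, then $M=\mathbb Z/\frac c2\oplus(\mathbb Z/2)^{N/2}$.*

*The only nonzero twist of level $0$ is a class of order two on $PSO(4k)$. For it, both K-groups are $\mathbb Z^{2^{n-1}}$.*

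For example, let $G=SU(N)/(\mathbb Z/p)$ with $p$ an odd prime. Then
$$M=\mathbb Z/c\oplus\big(\mathbb Z/\gcd(p^{v_p(N)},c)\big)^{p-1}.$$
This is the charge group described in [GG, (1.6) and (2.20)].

## 2. K-theory with finite coefficients

Fix a prime $p$. The letters $m,m'$ denote powers of $p$ greater than $1$. Write $K^*(X;m)$ for K-theory with $\mathbb Z/m$ coefficients. We use the following operations:

* $\rho$ is any reduction of coefficients;
* $\delta_m:K^*(X;m)\to K^{*+1}(X)$ is the Bockstein, and $Q=\rho\delta_m$ is the induced operation on $K^*(X;m)$;
* $\iota:K^*(X;m)\to K^*(X;m')$, for $m\mid m'$, is induced by $1\mapsto m'/m$.

Products in these theories go back to Araki and Toda. We use Strickland's treatment. Let $A$ be a commutative $KU$-algebra with even homotopy, and let $f\in A_0=\pi_0A$ be a non-zero-divisor. There is a cofibre sequence
$$A\xrightarrow{f}A\xrightarrow{\rho}A/f\xrightarrow{\delta}\Sigma A.$$
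We work in the homotopy category of $A$-modules and identify $\pi_2$ with $\pi_0$. The following facts are in [St, §3].

**(S1)** $A/f$ has unital products. Each is associative and has $\rho\delta$ as a derivation.

**(S2)** Each product satisfies $\mu\circ\mathrm{swap}=\mu+\kappa(\mu)\circ(\delta\wedge\delta)$ with $\kappa(\mu)\in A_0/f$. As $\mu$ varies, $\kappa(\mu)$ runs through one coset of $2(A_0/f)$. This coset is the reduced part of the quadratic power operation on $f$, restricted to $\mathbb RP^2$.

For $A=KU^Y$ that operation is $f\mapsto f^2+(\mathrm{sign}-1)\lambda^2f$ [At2]. So the coset is that of $\lambda^2f$.

**(S3)** Let $E$ be an even $A$-ring in which $f=0$. There is a unique unital map $\phi:A/f\to E$. Moreover $\mu_E(\phi\wedge\phi)-\phi\mu=v\circ(\delta\wedge\delta)$ for a unique $v\in\pi_2E$.

The swap negates $\delta\wedge\delta$. Hence $\phi$ is multiplicative if $\pi_*E$ is torsion-free and both $\mu_E(\phi\wedge\phi)$ and $\phi\mu$ are swap-invariant.

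We also use the identities
$$\lambda^2(u+v)=\lambda^2u+uv+\lambda^2v,\quad \psi^2u=u^2-2\lambda^2u,\quad \lambda^2(uv)=u^2\lambda^2v+\lambda^2u\,\psi^2v.$$

**Lemma 2.1.** *The theories $K^*(-;m)$ have associative products with the following properties.*

1. *All reductions are ring maps, and integral classes are graded-central. The map $\delta_m$ is graded-linear over integral classes, and $Q$ is a derivation.*
2. *The graded commutator of $u$ and $v$ is $0$ if $m>2$, and is $Qu\,Qv$ if $m=2$.*
3. *For $m\mid m'$ we have $\delta_m\rho=(m'/m)\delta_{m'}$ and $\delta_{m'}(\iota(u)v)=\delta_m(u\,\rho v)$.*

*Proof.* Take $A=KU^{\mathbb CP^\infty}$, so that $A_0=\mathbb Z[[y]]$ with $y$ the reduced Hopf bundle. Put $s=p+y$. Since $A_0/s\cong\mathbb Z_p$, each $A_0/s^a$ is torsion-free. If $p$ is odd, $2$ is invertible in it. If $p=2$ and $a\ge2$, then
$$\lambda^2(s^a)\equiv as^{2a-2}\lambda^2s\equiv0\pmod{2,\,s^a}.$$
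By (S2) we can therefore choose a commutative product on $A/s^a$ whenever $p^a>2$. For $p^a=2$ choose any product.

The maps $\phi:A/s^{a+1}\to A/s^a$ are multiplicative by (S3). For $p^a=2$, the required swap-invariance holds because $\delta\phi=s\delta$.

Base change along $A\to KU$, $y\mapsto0$, now gives products on $KU/m$ satisfying 1 and 2. For $m=2$ we use $\lambda^2(2)=1$.

The identities $\delta_m\rho=(m'/m)\delta_{m'}$ and $\delta_{m'}\iota=\delta_m$ are standard. The two maps
$$\mu(\iota\wedge1),\ \iota\mu(1\wedge\rho):KU/m\wedge_{KU} KU/m'\to KU/m'$$
agree on the bottom cell. As $\pi_1(KU/m')=0$, their difference factors through the top cell $\Sigma^2KU$. It therefore lifts to $KU$ and is killed by $\delta_{m'}$. This proves 3. ∎

We shall use the usual anticommutation of boundary maps in the following form. Suppose $K^{-1}(Y;m)=0$, and let $\omega\in K^0(Y,X)$ have image $m\xi\in K^0(Y)$. Then there is a unique $b\in K^{-1}(X;m)$ with coboundary $\rho\omega$, and
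$$\delta_mb=\pm\,\xi|_X \tag{2.1}$$
with a universal sign. The same statement holds for a cofibre sequence of $A$-modules, with an element of $A_0$ in place of $m$.

The next lemma is the source of the Clifford relations.

**Lemma 2.2.** *In this situation let $p=2$, let $Y=\mathbb CP^\infty$, let $X$ be nonempty, and let $\xi$ be a nonzero multiple of the reduced Hopf bundle $x$. Then $b^2=\lambda^2(\frac m2\xi)$ in $K^0(X;m)$.*

*Proof.* We lift the computation to a torsion-free ring, where squares are determined by commutators.

Let $m=2^a$ and $A=KU^{Y\times\mathbb CP^\infty}$, so $A_0=\mathbb Z[[x,y]]$. Put $\sigma=(2+y)^a$ and $f=\sigma\xi$. Give $A/\sigma$ the product induced by the choice in Lemma 2.1, and call its defect $\kappa$. Thus $\kappa=0$ if $m>2$.

Let $A^u=KU^{BU}$, and let $f^u$ be the universal reduced class. By (S2), $A^u/f^u$ has a product with defect $\lambda^2f^u$. By (S3), the map $A^u/f^u\to KU$ given by the base point is multiplicative.

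Represent $\omega$ by a map $(Y,X)\to(BU,*)$, and extend it to a map $Y\times\mathbb CP^\infty\to BU$ classifying $f$. Base change gives a product on $A/f$ with defect $\lambda^2f$, and a multiplicative map $A/f\to KU^X$. The induced map from the fibre $A$ of $A\to A/f$ to the fibre of $KU^Y\to KU^X$ sends $1$ to $\omega$.

Let $E=A/f\wedge_AA/\sigma$. Then $\pi_0E=A_0/\sigma$ is torsion-free, and $\delta_f:\pi_1E\to A_0/\sigma$ is bijective. Define $\tilde b$ by $\delta_f\tilde b=1$. The ring map $E\to KU^X/m$ sends $\tilde b$ to $b$. By (2.1), $\delta_\sigma\tilde b=\pm\xi$, and so $\delta_f\delta_\sigma\tilde b=0$.

Apply (S2) to both factors of $E$ and evaluate on $\tilde b\wedge\tilde b$, which the swap negates. With $\ell=\lambda^2\sigma$, we obtain in $A_0/\sigma$
$$2\tilde b^2=\pm\lambda^2f\pm\kappa\xi^2=\pm\ell(\xi^2-2\lambda^2\xi)\pm\kappa\xi^2 .$$
Since $\kappa\equiv\ell\pmod2$, we may write $\pm\ell\pm\kappa=2\gamma$ in $\mathbb Z[[y]]/\sigma$. Then $\tilde b^2=\pm\ell\lambda^2\xi+\gamma\xi^2$.

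At $y=0$, the element $\ell$ becomes $\binom m2\equiv m/2\pmod m$. Hence
$$b^2=\tfrac m2\lambda^2\xi+\gamma_0\xi^2,$$
where $\gamma_0\in\mathbb Z/m$ satisfies $2\gamma_0=m/2$ if $m>2$. For every $m$ this gives $\gamma_0\equiv\binom{m/2}2\pmod{m/2}$.

On $X$ we have $m\xi=0$, so $0=\lambda^2(m\xi)=m\lambda^2\xi+\binom m2\xi^2$. Thus $\frac m2\xi^2=0$ in $K^0(X;m)$. Therefore
$$b^2=\tfrac m2\lambda^2\xi+\tbinom{m/2}2\xi^2=\lambda^2(\tfrac m2\xi).\qquad∎$$

## 3. The Clifford complex

Since $R(\tilde G)=\mathbb Z[V_1,\dots,V_n]$, the ideal $J$ is generated by the image of the augmentation ideal of $R(\tilde G)$. So $\bar R$ is a $\lambda$-ring. Applying this description to $\Lambda^kV_i$ gives
$$\tbinom{d_i}k(\chi_i^k-1)\in J. \tag{3.1}$$
The $\chi_i$ generate $\Gamma$, and $\chi_i^{d_i}=1$ because $\det V_i$ is trivial. Elements of $J$ are boundaries in $C$. Call an element $\sum r_ie_i$ of $C$ *linear*.

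**Lemma 3.1.** *If $z$ and $v$ are linear and $\partial z=0$, then $z^2$ and $zv+vz$ lie in $J$.*

*Proof.* Work in $\bar R$. We have $2\eta_i=0$, and $\psi^2\eta_i=0$ by (3.1). Hence $\eta_i^2=\binom{d_i}2(\psi^2\eta_i-2\eta_i)=0$ and $2\lambda^2\eta_i=0$. For $v=\sum r_ie_i$ put $\eta(v)=\sum r_i\eta_i$. The identities for $\lambda^2$ give
$$v^2=\lambda^2\eta(v),\qquad vv'+v'v=\eta(v)\eta(v').$$
It remains to show that $\eta(z)=0$ for a cycle $z=\sum r_ie_i$.

In $\bar R$ we have $\eta(z)=\sum_{d_i\text{ even}}r_i\frac{d_i}2x_i$. Let $I'\subset\mathbb Z[\Gamma]$ be the ideal generated by the $x_i$ with $d_i$ odd. Twice this sum lies in $I'$, because $\partial z=0$. The quotient $\mathbb Z[\Gamma]/I'$ is a group ring and hence torsion-free, so the sum itself lies in $I'$.

Elements of $I'$ have odd order in $\bar R$, while $2\eta(z)=0$. So $\eta(z)=0$. ∎

Now localize at $p$. Put $m_i=p^{v_p(d_i)}$, and order the indices so that $m_1\le\dots\le m_n$. Let $\Gamma_i=\langle\chi_1,\dots,\chi_i\rangle$ and $k_i=[\Gamma_i:\Gamma_{i-1}]$. Write
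$$\chi_i^{k_i}-1=\sum_{l<i}r_{il}x_l,\qquad r_{il}\in\mathbb Z[\Gamma_{i-1}].$$
Then
$$z_i=(1+\chi_i+\dots+\chi_i^{k_i-1})e_i-\sum_{l<i}\frac{d_i}{d_l}r_{il}e_l \tag{3.2}$$
is a linear cycle in $C_{(p)}$. Put
$$\mathcal B_i=\{1,z_i\}\cup\{\chi_i^kx_i,\ \chi_i^ke_i:0\le k\le k_i-2\}.$$
A *word* is an ordered product $y_1\cdots y_n$ with $y_i\in\mathcal B_i$.

**Lemma 3.2.** *The words form a $\mathbb Z_{(p)}$-basis of $C_{(p)}$.*

*Proof.* Let $C_i$ be the subalgebra generated by $\Gamma_i$ and $e_1,\dots,e_i$. It is a free left $C_{i-1}$-module on the elements $\chi_i^k$ and $\chi_i^ke_i$ with $0\le k<k_i$. By (3.2), the change from this basis to $\mathcal B_i$ is invertible. Now use induction on $i$. ∎

The words with all factors in $\{1,z_i\}$ are the products $z_A$ for $A\subset\{1,\dots,n\}$. Every other word has a *leading index*, the least $i$ with $y_i\notin\{1,z_i\}$.

Let $\mathcal W$ be the set of words whose leading factor has the form $\chi_i^ke_i$. For such a word $w$ put $m(w)=m_i$, and let $w^\flat$ be obtained by replacing that $e_i$ by $x_i$. The Leibniz rule gives
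$$\partial w/m(w)=(\text{unit})\,w^\flat+(\text{a combination of words in }\mathcal W\text{ with leading index }i). \tag{3.3}$$
So the elements $z_A$, $w$ and $\partial w/m(w)$ form a basis of $C_{(p)}$, and
$$H(C)_{(p)}=\bigoplus_A\mathbb Z_{(p)}\,z_A\ \oplus\bigoplus_{w\in\mathcal W}\mathbb Z/m(w)\cdot[\partial w/m(w)]. \tag{3.4}$$

The number of $w\in\mathcal W$ with leading index $i$ is $2^{n-1}n_i$, where
$$n_i=(k_i-1)k_{i+1}\cdots k_n=[\Gamma:\Gamma_{i-1}]-[\Gamma:\Gamma_i].$$
If $n\ge2$, half of them are even, because each of the other factors ranges over equally many even and odd elements.

The same argument works with the exterior product in place of the Clifford product, and it then respects Koszul degree. In degree zero it gives $\bar R_{(p)}\cong\mathbb Z_{(p)}\oplus\bigoplus_i(\mathbb Z/m_i)^{n_i}$. Hence part 2 of Theorem A follows from part 1.

## 4. Proof of Theorem A

We keep the prime $p$ and the notation of §3. We construct a subring of $H(C)_{(p)}\times K^*(G)_{(p)}$ and show that it is the graph of an isomorphism.

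### Step 1. Linear classes

Consider the fibration $\tilde G\to G\to B\pi$. Over $G$, the bundle $\chi_i^{\oplus d_i}=\tilde G\times_\pi V_i$ is trivialized by $[g,v]\mapsto gv$. This defines $\omega_i\in K^0(B\pi,G)$ with image $d_ix_i$. It is pulled back from $K^0(\mathbb CP^\infty,G)$ along $B\chi_i$.

By Atiyah's theorem [At1], $K^0(B\pi)$ is the completion of $\mathbb Z[\Gamma]$ at the augmentation ideal, which is torsion-free, and $K^1(B\pi)=0$. So the coboundary $K^{-1}(G)\to K^0(B\pi,G)$ is injective, also with coefficients mod $m$.

Let $v=\sum r_ie_i\in C_{(p)}$ be a linear cycle, or a linear cycle mod $m$. Define $\langle v\rangle$, in $K^1(G)_{(p)}$ or $K^1(G;m)$ respectively, as the class with coboundary $\pm\sum r_i\omega_i$. By (2.1) we can fix the sign so that $\delta_m\langle v\rangle=\partial v/m$.

This construction is $\mathbb Z_{(p)}[\Gamma]$-linear and commutes with $\rho$, and $\iota\langle v\rangle=\langle(m'/m)v\rangle$. After fixing the signs of the $\beta_i$, the restriction of $\langle v\rangle$ to $\tilde G$ is $\sum\varepsilon(r_i)\beta_i$, where $\varepsilon$ is the augmentation.

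### Step 2. Common relations

Put
$$P=H(C)_{(p)}\times K^*(G)_{(p)},\qquad P_m=H(C/m)\times K^*(G;m).$$
The operations $\rho,\iota,\delta_m,Q$ act componentwise, with $\delta_m[w]=[\partial w/m]$ on the first factor. Parts 1 and 3 of Lemma 2.1, apart from the centrality statement, hold on the first factor by the Leibniz rule.

Map $\mathbb Z_{(p)}[\Gamma]$ diagonally to these rings. Write $z_i$ for $([z_i],\langle z_i\rangle)\in P$ and for its reductions. When $m\mid m_i$, write $e_i$ for $([e_i],\langle e_i\rangle)\in P_m$. Given $m$, let $j=j(m)$ be the least index with $m\mid m_j$, or $n+1$ if there is none.

The following relations hold in both components.

**(R1)** The $z_i$ square to zero, and they anticommute with each other and with the $e_l$.

In the first component this is Lemma 3.1. In the second, integral classes are graded-central. Odd integral classes square to zero because $K^*(U(N))$ is torsion-free.

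**(R2)** The elements $e_j,\dots,e_n\in P_m$ satisfy the Clifford relations in (1.1).

Only the second component needs proof. For $p$ odd, all the constants in these relations vanish mod $m$, and $K^*(G;m)$ is graded-commutative. For $p=2$, the squares are given by Lemma 2.2, since $\eta_i=\frac{d_i}2x_i$ in $K^0(G)$. The anticommutators are given by Lemma 2.1(2): if $m=2$ then $Qe_i=\eta_i$, and if $m>2$ then $m$ divides $\eta_i\eta_l$.

**(R3)** $\delta_me_i=(d_i/m)x_i$.

**(R4)** For $i\ge j$, let $z_i'\in P_m$ be the expression (3.2) with the terms $l<j$ omitted. Then $z_i-z_i'$ is a $\mathbb Z_{(p)}[\Gamma]$-combination of the elements $\iota(e_l)$, where $e_l\in P_{m_l}$ and $1<m_l<m$.

This follows from Step 1, because $d_i/d_l$ is divisible by $m/m_l$. In particular $z_i=z_i'$ when $m=p$.

### Step 3. The subring

Let $D_m\subset P_m$ be the $\mathbb Z_{(p)}[\Gamma]$-subalgebra generated by $z_1,\dots,z_n$ and $e_j,\dots,e_n$. It is stable under $Q$, and $\rho D_{m'}\subset D_m$ for $m\mid m'$. Put
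$$T_1=0,\qquad T_m=\sum_{m'\le m}\delta_{m'}(D_{m'}),\qquad T=\bigcup_mT_m,\qquad D=T+\sum_A\mathbb Z_{(p)}z_A.$$
Each $T_m$ is stable under multiplication by $\Gamma$ and by the $z_i$. We have $x_i\in T_{m_i}$ by (R3); if $m_i=1$, then $x_i=0$ in $P$.

For $m\le m'$, $u\in D_m$ and $u'\in D_{m'}$, we have
$$\delta_m(u)\,\delta_{m'}(u')=\delta_m(u\cdot\rho Qu')\in T_m, \tag{4.1}$$
and similarly in the other order. So $D$ is a graded $\mathbb Z_{(p)}[\Gamma]$-subalgebra of $P$.

### Step 4. The projection $D\to H(C)_{(p)}$ is bijective

A word $w\in\mathcal W$ with $m(w)>1$ defines an element of $D_{m(w)}$. Put $t_w=\delta_{m(w)}w$, so that $m(w)t_w=0$. By (3.4), it suffices to prove that the $t_w$ span $T$. We show by induction on $m$ that $T_m$ lies in their span.

Let $I\subset D_m$ be the ideal generated by the $x_l$ with $l<j$ and the $z_i-z_i'$ with $i\ge j$. These generators are graded-central. Indeed, they vanish if $m=p$, and $D_m$ is graded-commutative if $m>2$, by (R1), (R2) and $2\lambda^2\eta_i\in J$.

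For $u\in D_m$ and $l<j$, formula (4.1) gives $\delta_m(x_lu)=x_l\delta_mu\in T_{m_l}$. If also $m_l>1$, Lemma 2.1(3) gives
$$\delta_m(\iota(e_l)u)=\delta_{m_l}(e_l\,\rho u)\in T_{m_l}.$$
By (R4) it follows that $\delta_m(I)\subset T_{m/p}$.

The ring $D_m/I$ is generated by $z_1,\dots,z_{j-1}$ and a homomorphic image of the Clifford algebra on $e_j,\dots,e_n$ over $\mathbb Z_{(p)}[\Gamma/\Gamma_{j-1}]$. Lemma 3.2 applies verbatim to this Clifford algebra, with $z'_i$ in place of $z_i$. So $D_m/I$ is spanned by the words
$$z_A\,y_j\cdots y_n,\qquad A\subset\{1,\dots,j-1\},\quad y_i\in\mathcal B_i. \tag{4.2}$$

Let $u$ be such a word. If it has no leading index, then $\delta_mu=0$. If it has leading index $i$, then it lifts to $D_{m_i}$, and $\delta_mu=(m_i/m)\delta_{m_i}u$.

For $u\in\mathcal W$ this is a multiple of $t_u$. Otherwise $u=w^\flat$ for some $w\in\mathcal W$. By (R3) and the Leibniz rule, the right side of (3.3) equals $Qw$ in $D_{m_i}$. Applying $\delta_{m_i}Q=0$ expresses $\delta_{m_i}w^\flat$ in terms of the $t_{w'}$. This completes the induction.

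### Step 5. The projection $D\to K^*(G)_{(p)}$ is bijective

Take $m=p$, so that $I=0$. By (4.2) and (3.3), $D_p$ is spanned by the reductions of
$$z_A,\qquad w,\qquad t_w\qquad(A\subset\{1,\dots,n\},\ w\in\mathcal W,\ m(w)>1). \tag{4.3}$$
There are $2^n[\Gamma:\Gamma_{j-1}]$ of these elements.

The group $\Gamma/\Gamma_{j-1}$ is a $p$-group. To see this, note that $J$ maps to zero in $\mathbb F_p[\Gamma/\Gamma_{j-1}]$. Since $p\nmid\binom{d_i}{m_i}$, (3.1) gives $\chi_i^{m_i}\in\Gamma_{j-1}$.

For $i<j$ the integer $k_i$ divides $d_i$, so it is prime to $p$. By Step 1 and Hodgkin's theorem, the square-free ordered monomials in $z_1,\dots,z_{j-1},e_j,\dots,e_n$ therefore restrict to a basis of $K^*(\tilde G;p)$. The Leray–Hirsch theorem gives:

**(LH)** $K^*(G;p)$ is free on these $2^n$ monomials over $K^*(B\pi;p)=\mathbb F_p[\Gamma^{(p)}]$, where $\Gamma^{(p)}$ is the largest $p$-quotient of $\Gamma$.

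Thus $D_p$ maps onto $K^*(G;p)$, whose dimension is at least the number of elements in (4.3). Those elements therefore map to a basis.

By duality, a class in $K^*(G;m)$ is a $KU$-module map from a suspension of $KU/m$ to $KU^G$. Its restriction to the bottom cell is the Bockstein of the class, up to sign. So the classes $z_A$ and $w$ define a map
$$\bigvee_A\Sigma^{|A|}KU_{(p)}\ \vee\ \bigvee_w\Sigma^{|w|-1}KU/m(w)\longrightarrow (KU^G)_{(p)}.$$
We have just shown that it is an equivalence mod $p$. Both sides have finitely generated homotopy groups over $\mathbb Z_{(p)}$, so it is an equivalence. Hence
$$K^*(G)_{(p)}=\bigoplus_A\mathbb Z_{(p)}z_A\oplus\bigoplus_w\mathbb Z/m(w)\cdot t_w,$$
and the second projection is bijective.

### Step 6. Gluing the primes

We now have algebra isomorphisms $\Phi_p:H(C)_{(p)}\to K^*(G)_{(p)}$ for all $p$. Extend the augmentation to a map of differential algebras $\varepsilon:C\to K^*(\tilde G)$ by $e_i\mapsto\beta_i$.

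The composite of $\Phi_p$ with restriction to $\tilde G$ equals $\varepsilon$, because both are ring maps that kill torsion and they agree on the $z_i$. Restriction to $\tilde G$ is rationally injective. So $\Phi_p\otimes\mathbb Q$ is independent of $p$.

A finitely generated abelian group $B$ is the subgroup of $\prod_pB_{(p)}$ consisting of the families with a common image in $B\otimes\mathbb Q$. The $\Phi_p$ therefore assemble to an isomorphism $H(C)\cong K^*(G)$. This proves parts 1 and 2. ∎

### Proof of part 3

For $G=SO(3)^3$, the algebra $C/2$ has the relations
$$x_i^2=0,\qquad e_i^2=x_i,\qquad e_ie_j+e_je_i=x_ix_j,$$
and $Qe_i=x_i$. All torsion in $K^*(G)$ has order $2$, so $K^*(G)/2=\ker Q$.

The Tor ring mod $2$ is the same vector space with the exterior product. Call this ring $E$. It is bigraded by the degrees in $x$ and in $e$. It is generated in $x$-degree one, by the $x_ie_i$ and the images under $Q$ of the monomials in the $e_i$.

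The Clifford product is the exterior product, plus a term $\mu_1$ of bidegree $(1,-2)$, plus terms of higher $x$-degree. So $E$ is the associated graded ring of the local ring $K^*(G)/2$ for the powers of its maximal ideal.

Suppose $\phi:E\to K^*(G)/2$ is a ring isomorphism. After composing with an automorphism of $E$, we may write $\phi=\mathrm{id}+\phi_1+\cdots$, where $\phi_1$ raises $x$-degree by one. Then
$$\phi_1(uv)=\phi_1(u)v+u\phi_1(v)+\mu_1(u,v).$$
This equation still holds if we replace $\phi_1$ by its component of $e$-degree $-2$. That component kills all elements of $e$-degree at most one.

Put $u=Q(e_1e_2)$, $v=Q(e_1e_3)$ and $w=Q(e_1e_2e_3)$. Direct calculation in $E$ gives
$$uv=x_1w,\qquad (x_1e_1)w=0,$$
$$\mu_1(u,v)=x_1x_2x_3,\qquad \mu_1(x_1,w)=\mu_1(x_1e_1,w)=0.$$
The first relation forces $x_1\phi_1(w)=x_1x_2x_3$. The second forces $e_1x_1\phi_1(w)=0$. But $e_1x_1x_2x_3\neq0$, a contradiction. ∎

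## 5. Proof of Theorem B

A *twist* on a finite connected complex $X$ is a bundle of free rank-one $KU$-modules. We write tensor products of twists additively. Classes in $H^3(X;\mathbb Z)$ define twists. So do virtual real vector bundles of rank zero, and for an oriented bundle the twist is that of $W_3$ [ABG].

Call $\tau$ *$m$-trivial* if some $u\in K^0(X,\tau;m)$ restricts to a unit at a point.

**Lemma 5.1.**

1. *If $\tau$ is $m$-trivial, multiplication by $u$ gives isomorphisms $K^*(X,\sigma;m')\cong K^*(X,\sigma+\tau;m')$ for all twists $\sigma$ and all $m'\mid m$. They commute with reduction and pullback.*
2. *If $\tau\in H^3(X;\mathbb Z)$ is $m$-trivial, then $p\tau$ is $pm$-trivial.*
3. *If $X'\to X$ is a cyclic $p$-fold cover and $K^*(X,\tau;p)=0$, then $K^*(X',\tau;p)=0$.*

*Proof.* Part 1 follows by induction on cells.

For part 2, the obstruction to lifting $u^p$ to coefficients mod $pm$ is the reduction mod $p$ of $Q(u^p)$. The class $Qu$ is the reduction of an integral class, so it commutes with $u$. Permuting the factors of $p\tau$ has no effect here, because $H^2(K(\mathbb Z,3);\mathbb Z)=0$. Hence $Q(u^p)=pu^{p-1}Qu$, and the obstruction vanishes.

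For part 3, let $g$ generate the deck group. The mapping torus of $g$ is a principal circle bundle over $X$. Its twisted K-theory mod $p$ vanishes by the Gysin sequence. By the Wang sequence, $g-1$ is then invertible on $K^*(X',\tau;p)$. But $(g-1)^p=0$. ∎

We use the following description of $c(h)$. Let $L$ be the generating line bundle on $\Omega\tilde G$. Douglas [Do, Theorem 1.1 and §§2–4] shows that the spectral sequence
$$\operatorname{Tor}^{K_0\Omega\tilde G}(\mathbb Z,\mathbb Z_h)\Rightarrow K_*(\tilde G,h)$$
collapses without extensions, where $\mathbb Z_h$ is the module given by pairing with $L^h$. Thus $c(h)$ is the order of the class of a point. It is also the largest integer $c$ with $L^h\equiv1\pmod c$ in $K^0(\Omega\tilde G)$.

**Lemma 5.2.**

1. *If $p\mid c(h)$ and $\tilde G$ contains $SU(N)$ with Dynkin index one, then $p^{v_p(h)}\ge N$. In particular, $p\mid c(h)$ always implies $p\mid h$.*
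2. *If $\nu\ge1$ and $p^{\nu+1}\mid c(h)$, then $p^\nu\mid c(h/p)$.*

*Proof.* For part 1, restriction to $\mathbb CP^{N-1}\subset\Omega SU(N)$ gives $(1+x)^h\equiv1\pmod{p,x^N}$. The last assertion is the case of a long root $SU(2)$.

For part 2, recall that $\Omega\tilde G$ has only even cells. On each finite skeleton,
$$L^{h/p}=\sum_k\binom{1/p}k(L^h-1)^k.$$
For $k\ge1$ we have $v_p\binom{1/p}k\ge1-2k$. So the $k$-th term is divisible by $p^{(\nu-1)k+1}$, and hence by $p^\nu$. ∎

We prove Theorem B one prime at a time. Let $\pi_p$ be the Sylow $p$-subgroup of $\pi$. The covering $\tilde G/\pi_p\to G$ is an isomorphism on $\mathbb Z_{(p)}$-cohomology. It is therefore an isomorphism on $p$-local K-theory, twisted or not, and it preserves $S_{(p)}$. **So we assume from now on that $\pi$ is a $p$-group.**

**Lemma 5.3.** *Let $\tau$ be a twist on $G$ whose pullback to $\tilde G$ is $h\ne0$.*

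1. *If $\tau\in H^3(G;\mathbb Z)$, then $c(h)$ kills $K^*(G,\tau)$, and $|K^0(G,\tau)|=|K^1(G,\tau)|$.*
2. *If $\tau$ is primitive and $p\mid c(h)$, then $\tau$ is $p$-trivial. There is a largest $m$ for which $\tau$ is $m$-trivial, and this $m$ kills $K^*(G,\tau)_{(p)}$.*

*Proof.* (1) Since $\tilde G$ is $2$-connected, the action $\tilde G\times G\to G$ pulls $\tau$ back to $h\times1+1\times\tau$. This gives a pairing
$$K_*(\tilde G,h)\otimes K_*(G,\tau)\to K_*(G,\tau)$$
in which the class of a point acts invertibly. So $c(h)$ kills $K_*(G,\tau)$. By universal coefficients it also kills $K^*(G,\tau)$.

Let $H\subset G$ be the image of a long root $SU(2)$. Then $K^*(H,\tau)$ is finite. Filtering $G$ by the preimages of the skeleta of $G/H$ gives
$$\frac{|K^0(G,\tau)|}{|K^1(G,\tau)|}=\left(\frac{|K^0(H,\tau)|}{|K^1(H,\tau)|}\right)^{\chi(G/H)}.$$
The Euler characteristic $\chi(G/H)$ is zero because $n\geq2$.

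(2) Let $e$ be the order of the class of a point in $K_0(G,\tau)$. It divides $c(h)$. The Pontryagin product shows as above that $e$ kills $K_*(G,\tau)$ and $K^*(G,\tau)$. So the class of a point has maximal order and generates a direct summand. By universal coefficients, $\tau$ is $m$-trivial exactly when $m\mid e$.

If $p\nmid e$, then $K^*(G,\tau;p)=0$. Repeated use of Lemma 5.1(3) then gives $K^*(\tilde G,h;p)=0$, which contradicts $p\mid c(h)$. ∎

**Lemma 5.4.** *Let $\tau,\theta\in H^3(G;\mathbb Z)$, with $\tau$ of nonzero level. Suppose that $m$ kills $K^*(G,\tau)_{(p)}$ and that $\tau-\theta$ is $m$-trivial. Suppose also that*
$$K^i(G,\theta)_{(p)}\cong(\mathbb Z_{(p)}^2\oplus F)^{2^{n-2}}\qquad(i=0,1)$$
*with $F$ finite. Then $K^i(G,\tau)_{(p)}\cong(\mathbb Z/m\oplus F/m)^{2^{n-2}}$ for $i=0,1$.*

*Proof.* For any twist, consider the cokernel of $\rho:K^{i-1}(-;p^a)\to K^{i-1}(-;p)$. Its dimension is the number of nontrivial cyclic summands of $K^i_{(p)}$ of order less than $p^a$. By Lemma 5.1(1), the twists $\tau$ and $\theta$ therefore give the same number of summands of each order less than $m$, in each degree.

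The dimension of $K^0(-;p)$ is also the same for both twists. It equals the rank of $K^0$ plus the number of finite cyclic summands of $(K^0\oplus K^1)_{(p)}$. This determines the total number of summands of order $m$ for $\tau$. By Lemma 5.3(1), they are divided equally between the two degrees. ∎

**Lemma 5.5.** *If $p\mid c(h)$, then $h$ is the level of a primitive class in $H^3(G;\mathbb Z)$, except possibly when $G=PU(2^r)$ and $v_2(h)=r$.*

*Proof.* The group $H^4(BG;\mathbb Z)$ consists of the Weyl-invariant integral quadratic forms on the cocharacter lattice [He, Theorem 6]. Its classes suspend to primitive classes on $G$. So it suffices to show that $hq$ is integral on this lattice, where $q$ is the invariant form with value $1$ on short coroots.

Modulo $\mathbb Z$, the value of $q$ depends only on the class in $\pi$. Outside type $A$, the types with nontrivial centre are listed below.

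| Type | Denominators of $q$ divide | Subgroup of Dynkin index one |
|---|---|---|
| $B_n$, $D_4$ | $2$ | $SU(2)$ |
| $C_n$ | $4$ | $Sp(2)$ |
| $D_n$, $n\ge5$ | $8$ | $SU(5)$ |
| $E_6$ | $3$ | $SU(2)$ |
| $E_7$ | $4$ | $SU(3)$ |

If $\pi\neq1$, Lemma 5.2(1) shows that the listed denominator divides $h$. For $C_n$ we use instead that $c(h)$ divides the corresponding number for $Sp(2)$, which is $|h|/\gcd(h,6)$ [Do, Ro].

For $SU(N)/(\mathbb Z/d)$ we need $hN(N-1)/2d^2\in\mathbb Z$. By Lemma 5.2(1), $v_p(h)\ge v_p(N)$, and the inequality is strict unless $N$ is a power of $p$. So integrality fails only when $d=N=2^r$ and $v_2(h)=r$. ∎

Now let $\tau\in H^3(G;\mathbb Z)$ have level $h\ne0$, and put $\nu=v_p(c(h))$. If $\nu=0$, then $K^*(G,\tau)_{(p)}=0$ by Lemma 5.3(1), as the theorem asserts. So assume $\nu\ge1$.

### The case $G\ne PU(2^r)$

By Lemma 5.2(2), $p$ divides $c(h/p^{\nu-1})$. By Lemmas 5.5 and 5.3(2), there is a primitive $p$-trivial class $\tau_0$ of level $h/p^{\nu-1}$. By Lemma 5.1(2), $p^{\nu-1}\tau_0$ is $p^\nu$-trivial.

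The class $\theta=\tau-p^{\nu-1}\tau_0$ has level zero, so it is torsion. If $\theta=0$, then Lemmas 5.3(1) and 5.4, together with Theorem A(2), give $M_{(p)}=\bar R/p^\nu$.

Since $\pi_2G=0$, the torsion subgroup of $H^3(G;\mathbb Z)$ is $H^3(B\pi;\mathbb Z)$. This vanishes unless $\pi=(\mathbb Z/2)^2$, that is, unless $G=PSO(4k)$.

In that case the nonzero torsion class $\theta$ reduces mod $2$ to $a_1^2a_2+a_1a_2^2$, where $a_1,a_2$ is a basis of $H^1(G;\mathbb F_2)$. Its coproduct has the nonzero component $a_1^2\times a_2+a_2^2\times a_1$. So $\theta$ is not primitive. It follows that $\theta\neq0$ exactly when $\tau$ is not primitive.

The group $\pi$ has just one irreducible $\theta$-twisted representation. By the twisted completion theorem [La], $K^*(B\pi,\theta)$ is the completion of the twisted representation group, so it is $\mathbb Z$. The Leray–Hirsch argument of Step 5 then gives $\dim K^*(G,\theta;2)=2^n$, which is the rational rank. So there is no $2$-torsion. At odd primes $K^*(G,\theta)$ agrees with $K^*(\tilde G)$.

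Hence $K^i(G,\theta)\cong\mathbb Z^{2^{n-1}}$, which is the last assertion of Theorem B. Lemma 5.4 with $F=0$ gives the first exception.

### The case $G=PU(N)$, $N=2^r$, $\nu\ge2$

Here $v_2(h)=\nu+r-1$, and $H^3(G;\mathbb Z)$ is torsion-free. Apply the argument above starting from the level $h/2^{\nu-2}$. It shows that $\tau$ is primitive and $2^{\nu-1}$-trivial.

We claim that $\tau$ is not $2^\nu$-trivial. Granting this, Lemmas 5.3(2) and 5.4 give $M_{(2)}=\bar R/2^{\nu-1}$, as required.

Suppose that $u\in K^0(G,\tau;2^\nu)$ restricts to $1$ at a point. By Lemma 5.1(1), $Qu=u\cdot o$ for some $o\in K^1(G;2^\nu)$. Since $\nu\ge2$, the reduction $\bar o\in K^1(G;2)$ satisfies $Q\bar o=0$. We compute the pullback of $\bar o$ along the reflection map $\Sigma\mathbb CP^{N-1}\to SU(N)\to G$ in two ways.

First, index the generators by $V_i=\Lambda^i\mathbb C^N$. All the $d_i=\binom Ni$ are even, and only $d_{N/2}$ is not divisible by $4$. By (LH), we can write $\bar o=\sum r_Ie_I$ with $r_I\in\mathbb F_2[\Gamma]$. The constant term of $Q\bar o$ is $r_{\{N/2\}}x_{N/2}$. So $r_{\{N/2\}}$ is a non-unit and has augmentation zero. Products of reduced classes vanish on a suspension. Hence the pullback of $\bar o$ lies in the span of the $\beta_i$ with $i\ne N/2$.

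Identify $K^1(\Sigma\mathbb CP^{N-1})$ with $x\mathbb Z[x]/(x^N)$, where $x=L-1$. Up to sign, $\beta_i$ pulls back to the reduced part of $L\,\lambda^{i-1}(N-L)$. This is a polynomial in $x$ of degree $i$ with leading coefficient $\pm1$. So the pullback of $\bar o$ cannot be $x^{N/2}$.

Second, the twist on $\Sigma\mathbb CP^{N-1}$ has clutching function $L^{\pm h}$. The Mayer–Vietoris sequence and (2.1) show that $o$ pulls back to $\pm(L^{\pm h}-1)/2^\nu$. For $0<i<N$ we have
$$v_2\tbinom{\pm h}i=v_2(h)-v_2(i).$$
So this class reduces mod $2$ to $x^{N/2}$. This contradiction proves the claim.

### The case $G=PU(N)$, $N=2^r$, $\nu=1$

By the previous case, $2\tau$ is primitive and not $4$-trivial. By Lemma 5.1(2), $\tau$ is not $2$-trivial. By Lemma 5.3(2), $\tau$ is therefore not primitive.

The cross term in the coproduct of $\tau$ is thus the element of order two in
$$\tilde H^3(G\wedge G;\mathbb Z)\cong\operatorname{Tor}(\mathbb Z/N,\mathbb Z/N)\cong\mathbb Z/N.$$
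Let $a$ generate $H^1(G;\mathbb F_2)$. This element is the integral Bockstein of $a\times a$, which is nonzero because $\tilde H^2(G\wedge G;\mathbb Z)=0$.

Let $\zeta$ be the real line bundle with $w_1=a$, and let $\alpha$ be the twist of $\zeta-1$. Then $2\alpha=0$, since $2\zeta$ is complex. The cross term of $\alpha$ is the twist of $(\zeta-1)\boxtimes(\zeta-1)$, an oriented bundle with $w_2=a\times a$. So $\sigma=\tau+\alpha$ is primitive. By Lemma 5.3(2), it is $2$-trivial.

The sphere bundle of $\zeta$ is the double cover $G'$ of $G$. By (LH), the restriction $K^*(G;2)\to K^*(G';2)$ is onto, with kernel of dimension $2^{n-1}N$. By Lemma 5.1(1), the same holds after twisting by $\sigma$.

By the Thom isomorphism, the relative term in this restriction sequence is $K^{*-1}(G,\tau;2)$. So $\dim K^*(G,\tau;2)=2^{n-1}N$. By Lemma 5.3(1), the groups $K^0(G,\tau)_{(2)}$ and $K^1(G,\tau)_{(2)}$ are elementary abelian of equal order. Each therefore has dimension $2^{n-2}\cdot N/2$. This completes the proof of Theorem B. ∎
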